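\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{The Exact Range of Kolmogorov's Theorem for Low-Dimensional Invariant Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\begin{document}
\maketitle

\begin{center}
Abstract
\end{center}

A resonant torus of multiplicity $r$ of a nondegenerate integrable system is foliated by invariant tori of smaller dimension $d$. We ask whether one of them survives every small analytic perturbation, for a Diophantine frequency and $d\ge2$. It is proved that survival with uniform analytic bounds holds if and only if $r=1$ and the saddle condition of Plotnikov and Kuznetsov is satisfied. For the standard convex Hamiltonian with $r\ge2$ and $d\ge4$, even uniform bounds on finitely many derivatives fail. For some indefinite Hessians no continuous torus survives at all, and this can happen for all frequencies of a resonant surface at once.

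\tableofcontents

\section{Notation}

We write $\T^d=\R^d/2\pi\Z^d$, and $|l|=|l_1|+\dots+|l_d|$ for $l\in\Z^d$. A dot denotes the real scalar product, also when $\R^2$ is identified with $\mathbb C$. For a function $f$ on $\T^d$ with Fourier coefficients $\hat f_l$ we put
\[
\overline f=\hat f_0,\quad f^*=f-\overline f,\quad \|f\|=\sum_l|\hat f_l|,\quad |f|_t^2=\sum_l(1+|l|)^{2t}|\hat f_l|^2 .
\]
The norm $\|\cdot\|$, and the Sobolev norm $|\cdot|_t$ with $t>d/2$, define Banach algebras. Moreover $\|f\|\le C\|f\|_{C^{d+1}}$. For a function $F$ of angles $\varphi$ and actions $I$, $\|F\|_\varrho$ is the supremum of $|F|$ over the complex domain $|\mathrm{Im}\,\varphi_j|<\varrho$, $|I_j|<\varrho$.

\section{Problem formulation. Results}

\paragraph{Invariant tori.}
Let $n=d+r$, where $d\ge2$ and $r\ge1$. The angles are $(x,q)\in\T^d\times\T^r$ and the actions are $I=(y,p)\in\R^d\times\R^r$. We study the system
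\begin{equation}\label{system}
(\dot x,\dot q)=\nabla_IH,\quad \dot I=-\nabla_{x,q}H,\qquad H=H_0(I)+H_1(x,q,I),
\end{equation}
with a small real analytic $H_1$, under the following conditions.
\begin{itemize}
\item[{\bf H.1}] $H_0$ is real analytic, $\|H_0\|_\varrho<\infty$, $\nabla H_0(0)=(\omega,0)$, and the Hessian $S=H_0''(0)$ is invertible.
\item[{\bf H.2}] There are $c_0>0$ and $\tau\ge d-1$ such that $|\omega\cdot l|\ge c_0|l|^{-\tau}$ for all $l\in\Z^d\setminus\{0\}$.
\end{itemize}
Split the Hessian according to $I=(y,p)$:
\[
S=\begin{pmatrix}S_0&T^\top\\ T&A\end{pmatrix},\qquad K=S_0-T^\top A^{-1}T\quad\text{if }\det A\ne0 .
\]
Fix a closed real ball $\mathcal B$ about the origin, in the domain of $H_0$, on which $|\nabla H_0(I)-(\omega,0)|\ge c|I|$ with $c>0$.

\begin{definition}
Let $\omega$ have rationally independent components. An $\omega$-torus is a map $\theta\mapsto(\theta+u(\theta),q(\theta),I(\theta))$, with continuous $(u,q,I):\T^d\to\R^d\times\R^r\times\R^n$, which takes every line $\theta_0+\omega t$ to a solution of \eqref{system}.
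\end{definition}

For $H_1=0$ the resonant torus $\{I=0\}$ is foliated by the $\omega$-tori $q=\mathrm{const}$. In Kolmogorov's theorem, the admissible size of the perturbation and the strip of analyticity of the torus do not depend on the perturbation. We ask for the same here.

\begin{definition}\label{uniform}
$H_0$ has the Kolmogorov property if there are $\sigma,C_*,\delta_*>0$ such that, whenever $\|H_1\|_\varrho\le\delta_*$, system \eqref{system} has an $\omega$-torus for which $I(\T^d)\subset\mathcal B$ and $u,q,I$ are holomorphic and bounded by $C_*$ in the strip $|\mathrm{Im}\,\theta_j|<\sigma$.
\end{definition}

\paragraph{Earlier work.}
An old conjecture states that at least $r+1$ tori survive every small perturbation of a nondegenerate system; see \cite{KP} and the accounts in \cite{CG,QLY}. It is usually posed for convex $H_0$ and most frequencies. For a prescribed frequency and convex $H_0$ one torus is expected to survive, and \cite{CG} lists this as open for $r>1$. The periodic case $d=1$ is treated in \cite{BK}. The results of \cite{Tre,CW,QLY} impose nondegeneracy conditions on the perturbation.

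For arbitrary perturbations and $r=1$, Cheng \cite{Ch} considered convex $H_0$. Plotnikov and Kuznetsov \cite{PK} considered the saddle case
\begin{equation}\label{saddle}
r=1,\qquad A\ne0,\qquad AK\ \text{is negative definite};
\end{equation}
see also \cite{CFG}. Their result is that \emph{condition \eqref{saddle} implies the Kolmogorov property}. This is \cite[Theorems 2.2 and 6.2]{PK}, where $A$ is normalized to $1$, $\tau=n$, and the constants depend on the perturbation only through its norm. For general $\tau$ it is the case $r=1$ of \cite{Tr}. For $r\ge2$, Corsi and Gentile \cite{CG} treat reversible forced systems, and Trujillo \cite{Tr} asserts that a torus survives whenever $A$ and $K$ are definite of opposite signs.

\paragraph{Results.}
The first theorem determines all Hamiltonians with the Kolmogorov property. The new part is the necessity.

\begin{theorem}\label{T1}
Under Conditions {\bf H.1} and {\bf H.2}, $H_0$ has the Kolmogorov property if and only if \eqref{saddle} holds.
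\end{theorem}

In particular, no convex $H_0$ has this property. For $r\ge2$ the failure is not a mere loss of analyticity.

\begin{theorem}\label{T2}
Let $H_0=\omega\cdot y+\frac12|I|^2$, $d\ge4$, $r\ge2$, and let {\bf H.2} hold. There is an integer $s=s(d,\tau)$ with the following property. For every $\varrho>0$ there are real analytic $H_1^{(j)}$, polynomial in $I$, such that $\|H_1^{(j)}\|_\varrho\to0$ and no subsequence of $H_0+H_1^{(j)}$ has $\omega$-tori that are bounded in $C^s$.
\end{theorem}

For indefinite Hessians the tori can disappear altogether. Thus the conjecture is false if the Hessian is only assumed to be nondegenerate.

\begin{theorem}\label{T3}
$(\mathbf i)$ For every $r\ge1$ there are a quadratic $H_0$ satisfying {\bf H.1} and {\bf H.2}, a fixed $H_1$, real analytic for $|p|<1$, and $\e_j\to0$ such that $H_0+\e_jH_1$ has no $\omega$-torus in the region $|p|\le1/2$. In this example $A=0$ if $r=1$, and $A$ is invertible if $r\ge2$.

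$(\mathbf{ii})$ Let $d=4$, $r=12$, and
\[
H_0=\omega\cdot y+y_1y_3+y_2y_4+\sum_{j=1}^6p_jp_{j+6}.
\]
For every $\varrho>0$ there are real entire $H_1$ with $\|H_1\|_\varrho$ arbitrarily small such that the region $|I|\le1$ contains no $\omega'$-torus of $H_0+H_1$, for any $\omega'\in\R^4$ with rationally independent components.
\end{theorem}

Theorems \ref{T1} and \ref{T2} do not exclude tori whose norms blow up as the perturbation tends to zero. Bare existence for convex $H_0$ with $r\ge2$, for one frequency or for most of them, is not decided here. Theorem \ref{T1} does show that the existence statements of \cite{Ch}, and of \cite{Tr} for $r\ge2$, cannot hold with uniform analytic bounds. It therefore conflicts with the iteration in \cite[\S3.1]{Tr}, which would give such bounds. The normal form of \cite[\S2.4]{Tr} contains no gyroscopic term $p\cdot\beta q$ with antisymmetric $\beta$. Such a term cannot occur for $r=1$, and it is exactly the term used in case (c) of Appendix \ref{appA}. Its counterpart for forced systems was isolated in \cite{CG}, where reversibility removes it.

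The paper is organized as follows. In all the examples, every candidate for survival has a normal frequency in resonance with $\omega$. A very weak resonant force then destroys it, provided that the frequency does not change with the amplitude. Section \ref{S3} sets up a rescaled problem. In Section \ref{S4} we make the frequency constant to high order and prove Theorem \ref{T1}. In Section \ref{S5} we make it exactly constant and prove Theorem \ref{T2}. Section \ref{S6} is independent of these and proves Theorem \ref{T3}. We use the classical variational Lyapunov--Schmidt reduction for periodic orbits, cf.\ \cite{Mo}, and the known device of letting conserved actions serve as parameters, see for instance \cite{FPSS}.

\section{The rescaled problem}\label{S3}

\subsection{Choice of the resonance}

\begin{lemma}\label{arith}
For every integer $M\ge2$ there are $c>0$ and a sequence of primitive vectors $k\in\Z^d$, $|k|\to\infty$, such that the numbers $\e=\omega\cdot k$ satisfy
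\[
c|k|^{-\tau}\le\e\le c^{-1}|k|^{-1},\qquad |\omega\cdot l|\ge c\e\quad\text{for }0<|l|\le M|k|.
\]
\end{lemma}
\begin{proof}
Let $\psi(R)=\min_{0<|l|\le R}|\omega\cdot l|$. By {\bf H.2} and the pigeonhole principle, $c_0R^{-\tau}\le\psi(R)\le CR^{1-d}\le C/R$. The lower bound forces $\psi(M^{j+1})\ge(2M)^{-\tau}\psi(M^j)$ for infinitely many $j$. For such $j$ choose $k$ with $|k|\le M^j$ and $\omega\cdot k=\psi(M^j)$. It is primitive by minimality.
\end{proof}

In Sections \ref{S3}--\ref{S5} the vector $k$ runs through such a sequence, $|k|$ is large, and constants do not depend on $k$. We put
\[
\e=\omega\cdot k,\qquad \mu=e^{-(\varrho+1)|k|},\qquad \partial=\omega\cdot\nabla_\theta,\qquad D=\e^{-1}\partial .
\]
Note that $\mu$ is smaller than any power of $\e$. Our perturbations have the form
\begin{equation}\label{form}
H_1=\e\sum_{1\le|m|\le m_0}U_m(q)I^m+\e^2U_0(q)+\e^2\mu\,g(q)\cos(k\cdot x).
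\end{equation}
Here $g$ is a fixed trigonometric polynomial, and the real analytic functions $U_m$ are bounded for $|\mathrm{Im}\,q_j|<\varrho$ uniformly in $k$. Hence $\|H_1\|_\varrho\le C\e$.

Put $I=\e J$, $J=(Y,P)$, and define $h(J,q)$ by
\begin{equation}\label{defh}
H=H_0(0)+\omega\cdot y+\e^2\{h(J,q)+\mu\,g(q)\cos(k\cdot x)\}.
\end{equation}
On bounded sets $h$ is analytic uniformly in $k$. An $\omega$-torus satisfies, with $x=\theta+u$,
\begin{equation}\label{eqs}
\begin{aligned}
Du&=h_Y,& DY&=\mu\,g(q)\,k\sin(k\cdot x),\\
Dq&=h_P,& DP&=-h_q-\mu\nabla g(q)\cos(k\cdot x).
\end{aligned}
\end{equation}
After a shift of $\theta$ we may and do assume that $\overline u=0$.

\subsection{Localization}

\begin{lemma}\label{local}
Let $\kappa\ge1$ and $s\ge d+2\tau(\kappa+1)$. Suppose that for infinitely many $k$ there are $\omega$-tori with $I(\T^d)\subset\mathcal B$ and with $u,q,I$ bounded in $C^s$. Then $|\overline J|\le C$ and
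\[
\|u\|+\|q^*\|+\|J^*\|+|\nabla h(\overline J,\overline q)|\le C\e^\kappa .
\]
\end{lemma}
\begin{proof}
If $0<|\omega\cdot l|<\sqrt\e$, then $|l|\ge c\e^{-1/(2\tau)}$. Therefore
\begin{equation}\label{cut}
\|f^*\|\le\e^{-1/2}\|\partial f\|+C\e^{\kappa+1}\qquad\text{for }f=u,q,I.
\end{equation}
The $C^{d+1}$ bounds show that $\|U_m(q)\|+\|\nabla U_m(q)\|\le C$. They also show that the terms with $\mu$ in \eqref{eqs} have norms at most $C|k|^{d+2}\mu\le\sqrt\mu$. Hence $\|\partial I\|\le C\e(\|I\|+\e)$, and so $\|I^*\|\le C\sqrt\e\,(\|I\|+\e)$. Averaging the equation
\[
\partial(u,q)=\nabla H_0(I)-(\omega,0)+\nabla_IH_1
\]
and using the choice of $\mathcal B$, we get $|\overline I|\le C(\|I^*\|+\e)$. Thus $\|J\|\le C$ and $\|J^*\|\le C\sqrt\e$. The same equation and \eqref{cut} now give $\|q^*\|\le C\sqrt\e$.

Let $X=(u,q,J)$. Expanding $\nabla h$ at $(\overline J,\overline q)$ in \eqref{eqs} and using $\overline{DX}=0$, we obtain
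\[
\|DX\|+|\nabla h(\overline J,\overline q)|\le C(\|X^*\|+\sqrt\mu).
\]
By \eqref{cut}, $\|X^*\|\le C\sqrt\e\,(\|X^*\|+\sqrt\mu)+C\e^\kappa$. This proves the lemma.
\end{proof}

\subsection{Operator equation}

We call a critical point $X_0=(J_0,\alpha)$ of $h$ \emph{resonant} if two conditions hold. First, $h''(X_0)$ is invertible. Second, the linearization at $X_0$ of the system $\dot q=h_P$, $\dot P=-h_q$, with $Y$ frozen, has simple eigenvalues $\pm i$, and its other eigenvalues belong to $\{\pm\frac12,\pm\frac i2\}$.

Fix such a point. Let $w=(Y,P,\xi)$ now denote a deviation from $X_0$ in which $Y$ is constant and $P,\xi$ are functions of $\theta$. The $L^2$ gradient of the action $\mathcal A(w)=\overline{P\cdot D\xi-h(X_0+w)}$ is
\[
\cF(w)=\big(-\overline{h_Y},\ D\xi-h_P,\ -DP-h_q\big)=\cL w-\cN(w).
\]
Here $\cL$ is linear and symmetric, and $\cN(w)=O(\|w\|^2)$ is analytic and contains no derivatives of $w$. On constants $\cL=-h''(X_0)$. On a Fourier mode $l\ne0$ it acts as a Hermitian matrix $L(\nu_l)$, where $\nu_l=\omega\cdot l/\e$. For real $\nu$, $L(\nu)$ can be singular only at $\nu=\pm1,\pm\frac12$, and $L(\nu)^{-1}=O(1/|\nu|)$ at infinity.

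With an $\omega$-torus we associate $w=(\overline Y,P,q)-X_0$. By \eqref{eqs},
\begin{equation}\label{Fw}
\cF(w)=\mu\big(0,0,\nabla g(q)\cos(k\cdot x)\big)+O(Y^*)
\end{equation}
in any of our algebra norms in which $w$ and $Y^*$ are small.

A \emph{loop} is a $w$ that depends only on $\phi=k\cdot\theta$. On loops $D=d/d\phi$, and the kernel of $\cL$ consists of the functions
\[
w_\zeta=\mathrm{Re}\big(\zeta\,(0,v_P,v_\xi)\,e^{i\phi}\big),\qquad\zeta\in\mathbb C,
\]
where $(v_P,v_\xi)$ is an eigenvector for the eigenvalue $i$. Let $\Pi$ be the orthogonal projection onto this kernel, so that $\Pi\cL=0$. For small $\zeta$ the equation
\begin{equation}\label{LS}
\gamma=w_\zeta+\cL^{-1}(1-\Pi)\cN(\gamma)
\end{equation}
has a unique small solution $\gamma_\zeta$ among loops. It is real analytic in $\zeta$, and rotations of $\zeta$ correspond to shifts of $\phi$. Moreover $(1-\Pi)\cF(\gamma_\zeta)=0$.

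\section{Bifurcation equation. Proof of Theorem \ref{T1}}\label{S4}

Sufficiency was quoted above. Assume that \eqref{saddle} fails and that $H_0$ nevertheless has the Kolmogorov property, with some $\sigma\le1$.

We may suppose that $A$ is invertible. Indeed, the Kolmogorov property passes to $H_0+\frac\lambda2|p|^2$ for small $\lambda$, and $A+\lambda$ is invertible for small $\lambda\neq0$. If $r=1$ and $A=0$, the new product $AK$ equals $\lambda S_0-T^\top T$. Take $\mathbf e\ne0$ with $T\mathbf e=0$, and choose the sign of $\lambda$ so that $\lambda S_0\mathbf e\cdot\mathbf e\ge0$. Then \eqref{saddle} still fails. Replacing $(H,\omega)$ by $(-H,-\omega)$ if necessary, we may also suppose that $A$ has a positive eigenvalue.

\subsection{Construction of the perturbation}

The failure of \eqref{saddle} is used only in the following lemma.

\begin{lemma}\label{linear}
For every $m\in\{0,\dots,r\}$ there are an invertible symmetric $r\times r$ matrix $Q$ with $m$ negative eigenvalues and an $n\times r$ matrix $G$ such that the origin is a resonant critical point of
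\[
h_2(J,\xi)=\tfrac12S(J+G\xi)\cdot(J+G\xi)-\tfrac12Q\xi\cdot\xi .
\]
\end{lemma}
\begin{proof}See Appendix \ref{appA}.\end{proof}

Since $A$ is invertible, $v_\xi\ne0$. Choose a real linear form $\ell$, and normalize the eigenvector, so that $\ell(v_\xi)=1$. Fix an integer $N\ge8(\varrho+1)/\sigma$.

Take a smooth Morse function on $\T^r$ with critical set $\mathcal C$. To each $\alpha\in\mathcal C$ assign the objects $Q_\alpha,G_\alpha,\ell_\alpha$ that correspond to its index, and write $\xi=q-\alpha$. By the Morse lemma, a local diffeomorphism brings the function to the form $\mathrm{const}+\frac12Q_\alpha\xi\cdot\xi$. Composing with a reflection that preserves $Q_\alpha$, we make this diffeomorphism preserve orientation. Its germ then extends to a diffeomorphism supported near $\alpha$. So we may assume that the function has this form near every $\alpha$.

Trigonometric polynomials are dense in $C^{2N+1}$ and realize arbitrary jets on a finite set. Hence there are trigonometric polynomials $\Psi$, $b$, $g$, and $\chi_{\alpha j}$ for $\alpha\in\mathcal C$, $2\le j\le N$, with the following properties. The critical set of $\Psi$ is $\mathcal C$. At each $\alpha\in\mathcal C$, up to $O(|\xi|^{2N+2})$,
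\[
\Psi=\Psi(\alpha)+\tfrac12Q_\alpha\xi\cdot\xi,\quad b=G_\alpha\xi,\quad g=\ell_\alpha(\xi),\quad \chi_{\alpha j}=\ell_\alpha(\xi)^{2j},
\]
and $\chi_{\alpha'j}=0$ for $\alpha'\ne\alpha$. With parameters $\mathbf c=(c_{\alpha j})$ we set
\[
H_1=\e\,Sb\cdot I+\e^2\Big\{\tfrac12Sb\cdot b-\Psi+\sum c_{\alpha j}\chi_{\alpha j}+\mu\,g\cos(k\cdot x)\Big\}.
\]
The corresponding $h$ is analytic in $(\e,\mathbf c)$ near zero. At $(\e,\mathbf c)=0$ it equals
\[
h^0=\tfrac12S(J+b)\cdot(J+b)-\Psi,
\]
whose critical points are $(0,\alpha)$, $\alpha\in\mathcal C$. The $2$-jet of $h$ at these points does not depend on $(\e,\mathbf c)$. So they are resonant critical points of $h$.

\begin{lemma}\label{flat}
There is $\mathbf c(\e)=O(\e)$ such that, at every $\alpha\in\mathcal C$ and uniformly for small $\e$ and $\zeta$,
\[
\|\gamma_\zeta\|\le C|\zeta|,\qquad\|\cF(\gamma_\zeta)\|\le C|\zeta|^{2N+1}.
\]
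\end{lemma}
\begin{proof}
The problem for loops does not involve $k$, so we may treat $\e$ as a free parameter. The function $\mathcal A(\gamma_\zeta)$ is analytic in $(\zeta,\e,\mathbf c)$ and invariant under rotations of $\zeta$. Its quadratic part vanishes, because $\cL w_\zeta=0$. Thus
\[
\mathcal A(\gamma_\zeta)=\mathcal A(0)+\sum_{j\ge2}f_{\alpha j}(\e,\mathbf c)|\zeta|^{2j}.
\]
Since $(1-\Pi)\cF(\gamma_\zeta)=0$, the gradient of this function with respect to $w_\zeta$ is $\cF(\gamma_\zeta)$. For the same reason, its derivative in $c_{\alpha'j}$ is minus the mean of $\chi_{\alpha'j}$ along the loop.

At $(\e,\mathbf c)=0$ we have $h=\mathrm{const}+h_2+O(|w|^{2N+2})$. Hence $\gamma_\zeta=w_\zeta+O(|\zeta|^{2N+1})$, and $f_{\alpha j}(0,0)=0$ for $j\le N$. Up to $O(|\zeta|^{2N+2})$, the mean of $\chi_{\alpha'j}$ equals $|\zeta|^{2j}\,\overline{\cos^{2j}\phi}$ if $\alpha'=\alpha$, and zero otherwise. So the Jacobian of $(f_{\alpha j})_{j\le N}$ with respect to $\mathbf c$ is diagonal and invertible. The implicit function theorem gives $\mathbf c(\e)$ for which all these coefficients vanish.
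\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Take $k$ from Lemma \ref{arith} with $M=2N+1$, and $\mathbf c=\mathbf c(\e)$. For large $|k|$ the Kolmogorov property gives an $\omega$-torus whose Fourier coefficients are $O(e^{-\sigma|l|})$. By Lemma \ref{local}, along a subsequence $(\overline J,\overline q)$ tends to a critical point $X_0=(0,\alpha)$ of $h^0$, and $\|w\|\to0$.

{\bf Step 1. Linear estimates.} By the choice of $N$, the modes $|l|>N|k|$ contribute at most $C\e^{-1}e^{-\sigma N|k|/2}\le\mu^3$ to the norms of $u,q,J$. Let $0<|l|\le N|k|$ and $l\ne\pm k$. The vectors $l\pm k$ and $2l\pm k$ are nonzero, the latter because $k$ is primitive, and their length is at most $M|k|$. By Lemma \ref{arith}, $\nu_l$ stays at a fixed distance from $0,\pm\frac12,\pm1$. The same is true for $l=jk$ with $|j|\ge2$. Therefore
\begin{equation}\label{lin}
\|u\|\le C(\|Du\|+\mu^3),\quad \|Y^*\|\le C(\|DY\|+\mu^3),\quad \|z\|\le C(\|\cL z\|+\mu^3)
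\end{equation}
for every $z$ such that $\Pi z=0$ and $w-z$ is a loop.

{\bf Step 2. The torus is exponentially close to $X_0$.} Put $\eta=e^{-\sigma|k|/2}$, so that $\eta\ge\sqrt\mu$. Define $\zeta$ by $\Pi w=w_\zeta$. Then $|\zeta|\le C\e^{-1}e^{-\sigma|k|}\le\eta$.

The terms with $\mu$ in \eqref{eqs} have norms at most $\sqrt\mu$. By \eqref{lin} and \eqref{Fw}, $\|Y^*\|+\|\cF(w)\|\le C\sqrt\mu$. Applying \eqref{lin} to $z=w-w_\zeta$ gives $\|w\|\le C(\eta+\|w\|^2)$, and so $\|w\|\le C\eta$. Next, $Du=h_Y$ gives $\|u\|\le C\eta$, whence $\|e^{ik\cdot x}-e^{ik\cdot\theta}\|\le C|k|\eta$. Since $g(\alpha)=0$, the bound for $Y^*$ improves to $\|Y^*\|\le C\mu|k|\eta$. Consequently
\begin{equation}\label{force}
\cF(w)=\mu\,\mathbf f+O(\mu|k|\eta),\qquad \mathbf f=\big(0,0,\nabla g(\alpha)\cos\phi\big).
\end{equation}

{\bf Step 3. The bifurcation equation has no solution.} Let $z=w-\gamma_\zeta$, so that $\Pi z=0$. Since $\eta^{2N+1}\le\mu^8$, Lemma \ref{flat} and \eqref{force} give
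\[
\cL z=\cF(w)-\cF(\gamma_\zeta)+\cN(w)-\cN(\gamma_\zeta)=\mu\,\mathbf f+O(\mu|k|\eta+\eta\|z\|).
\]
By \eqref{lin}, $\|z\|\le C\mu$. Applying $\Pi$ and dividing by $\mu$, we get $\|\Pi\mathbf f\|\le C|k|\eta\to0$. But the scalar product of $\mathbf f$ with $w_1$ equals $1/2$, because $\ell_\alpha(v_\xi)=1$. This contradiction proves Theorem \ref{T1}. \qed

\section{Convex Hamiltonian. Proof of Theorem \ref{T2}}\label{S5}

A $C^s$ bound makes $\zeta$ only polynomially small. We therefore need an exact family of $2\pi$-periodic orbits, and its Floquet multipliers must not run into further resonances.

It suffices to treat $r=2$, since the perturbation can be taken independent of the other pairs $(q_j,p_j)$. Write $Y=(Z,Z',Y'')\in\R^2\times\R^2\times\R^{d-4}$, and put
\[
\vartheta(q_1)=q_1+\tfrac18\sin2q_1-\tfrac1{24}\sin6q_1,\qquad E=\tfrac12P_1^2+\tfrac12|Z-e^{i\vartheta(q_1)}|^2,
\]
\begin{equation}\label{hconv}
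h=(1+\delta a)E+\tfrac12(1+\delta^2b)P_2^2+\tfrac12|Z'-\tfrac12e^{iq_2}|^2+\tfrac12|Y''|^2+\delta^2V .
\end{equation}

\begin{lemma}\label{exact}
There is an integer $m$ with the following property. For every $\varrho$ and all small $\delta>0$ there are polynomials $a,b,V$ in $Z\in\R^2$ of degree at most $m$, with coefficients real analytic in $q_2\in\T$ and bounded for $|\mathrm{Im}\,q_2|<\varrho$ uniformly in $\delta$, such that:

$(\mathbf i)$ $h$ has eight critical points $X_0$ at which $q_1\in\frac\pi2\Z$ and $|h''(X_0)^{-1}|\le C\delta^{-2}$. In a given bounded set, every $X$ with $|\nabla h(X)|\le\delta^3$ lies within $C\delta^{-2}|\nabla h(X)|$ of one of them.

$(\mathbf{ii})$ For frozen $Y$, the linearization at $X_0$ splits into an oscillator $(q_1,P_1)$ of frequency $1$ and an oscillator $(q_2,P_2)$ of frequency $1/2$.

$(\mathbf{iii})$ Each $X_0$ is the limit of a continuous family of nonconstant $2\pi$-periodic solutions with $\overline{h_Y}=0$. Their Floquet multipliers, for frozen $Y$, are $1,1,-1,-1$.
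\end{lemma}
\begin{proof}See Appendix \ref{appB}.\end{proof}

Take $k$ from Lemma \ref{arith} with $M=2$. Put $\delta=\e^{m+1}$ and $g=\sin2q_1$, and define $H$ by \eqref{defh}. Then $H-H_0$ has the form \eqref{form}. Suppose that infinitely many of these Hamiltonians have $\omega$-tori bounded in $C^s$. Here $\mathcal B$ may be any ball.

Fix an integer $t\ge2\tau$. Below, $L$ stands for various exponents that depend only on $t,\tau,d,m$. The exponent $\kappa$ is chosen large compared with them, and then $s$ is chosen large compared with $\kappa$.

{\bf Step 1. Localization.} By Lemmas \ref{local} and \ref{exact}$(\mathbf i)$, for large $s$ the $L^2$ norms of $u$ and of $(J,q)-X_0$ are smaller than any prescribed power of $\e$, for one of the points $X_0$. Their $|\cdot|_{8t}$ norms are $O(1/\e)$. By interpolation,
\[
|u|_{4t}+|w|_{4t}\le\eta:=\e^\kappa .
\]
Recall that $g$ vanishes at $X_0$ and that $|k|\le C/\e$. Hence \eqref{eqs} and {\bf H.2} give $|Y^*|_t\le C|DY|_{t+\tau}\le\e^{-L}\mu\eta$. By \eqref{Fw},
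\begin{equation}\label{force2}
|\cF(w)-\mu\mathbf f|_t\le\e^{-L}\mu\eta,
\end{equation}
with $\mathbf f$ as in \eqref{force}. By $(\mathbf{ii})$ and $|\partial_{q_1}g(X_0)|=2$, we have $|\Pi\mathbf f|_0\ge c$.

{\bf Step 2. The family of loops.} On loops, $\cL^{-1}(1-\Pi)$ has norm $O(\delta^{-2})$. So \eqref{LS} defines $\gamma_\zeta=O(|\zeta|)$ in $H^{4t}(\T)$, real analytically for $|\zeta|\le c\delta^2$. By uniqueness, the small orbits in $(\mathbf{iii})$ and their time shifts are loops $\gamma_\zeta$, and the corresponding $\zeta$ fill a punctured neighborhood of zero. By analyticity, for all $|\zeta|\le c\delta^2$ we have $\cF(\gamma_\zeta)=0$, and the monodromy matrix $\mathcal M$ of $\gamma_\zeta$ has eigenvalues $1,1,-1,-1$.

Define $\zeta$ by $\Pi w=w_\zeta$, and put $z=w-\gamma_\zeta$ and $\cL_\zeta=\cF'(\gamma_\zeta)$. Then $|\zeta|\le C\eta$, $\Pi z=0$, $|z|_{4t}\le\e^{-L}\eta\le1$, and
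\begin{equation}\label{taylor}
|\cL_\zeta z-\cF(w)|_t\le C|z|_t^2\le C|z|_0^{3/2}.
\end{equation}

{\bf Step 3. Linear estimate.} We claim that
\begin{equation}\label{tame}
|z|_0\le\e^{-L}|\cL_\zeta z|_t .
\end{equation}
The operator $\cL_\zeta$ preserves each class $l+\Z k$ of Fourier modes. On the class $\Z k$ it differs from $\cL$ by $O(\eta)$, so the estimate holds there with the constant $C\delta^{-2}$.

In any other class choose a shortest vector $l$, and write the component of $z$ as $e^{il\cdot\theta}z_l(\phi)$. The function $e^{i\nu_l\phi}z_l(\phi)$ solves the inhomogeneous variational equation along $\gamma_\zeta$, with $Y$ frozen. It is multiplied by $e^{2\pi i\nu_l}$ over a period. The matrix $\mathcal M$ is bounded, and $\det(e^{2\pi i\nu_l}-\mathcal M)=(e^{4\pi i\nu_l}-1)^2$. By variation of constants, the inverse of $\cL_\zeta$ on this class has $L^2$ norm at most $C\,\mathrm{dist}(2\nu_l,\Z)^{-2}$.

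Let $j$ be the integer nearest to $2\nu_l$. Since $k$ is primitive and $l\notin\Z k$, we have $0<|2l-jk|\le C\e^{-2}|l|$. By {\bf H.2}, $\mathrm{dist}(2\nu_l,\Z)\ge c\e^{2\tau}|l|^{-\tau}$. As $l$ is shortest in its class and $t\ge2\tau$, summation over the classes gives \eqref{tame}.

{\bf Step 4. Contradiction.} By \eqref{force2}--\eqref{tame}, $|z|_0\le\e^{-L}(\mu+|z|_0^{3/2})$. Since $|z|_0\le C\eta$, this gives $|z|_0\le2\e^{-L}\mu$. Also $|\Pi\cL_\zeta z|_0=|\Pi(\cL_\zeta-\cL)z|_0\le C\eta|z|_0$. Applying $\Pi$ in \eqref{force2} and \eqref{taylor}, we obtain
\[
c\mu\le\e^{-L}(\mu\eta+\mu^{3/2}).
\]
This is false for $\kappa>L$ and large $|k|$. Theorem \ref{T2} is proved. \qed

\section{Complete destruction. Proof of Theorem \ref{T3}}\label{S6}

We use two elementary facts about a continuous $\omega$-torus. First integrals are constant on it, and the time derivatives of $u,q,I$ have zero mean.

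\subsection{Proof of $(\mathbf i)$}

Let $r=1$, $d=7$, and let $\omega$ be Diophantine. Choose $k_j\in\Z^7$, supported on the coordinates $4$ and $5$, so that $\nu_j=\omega\cdot k_j$ satisfy $0<\nu_{j+1}\le\nu_j/4$ and $\nu_1<1/16$. Put
\[
f=\sum_{j\ge1}2^{-j}\nu_je^{-|k_j|^2}e^{ik_j\cdot x},\qquad Z=\sqrt{2(1+p)}\,e^{iq},\qquad \eta=y_2+iy_3,
\]
\[
H_0=\omega\cdot y+y_1p+\tfrac12|\eta|^2+y_4y_6+y_5y_7,\qquad H_1=(f-\eta)\cdot Z .
\]
The Hessian of $H_0$ is invertible. Let $\e=\e_j=\sqrt{\nu_j}$, and suppose that $H_0+\e H_1$ has an $\omega$-torus in $|p|\le1/2$.

The quantities $y_1,\eta,y_6,y_7$ are first integrals. The equations $\dot x_4=\omega_4+y_6$ and $\dot x_5=\omega_5+y_7$ give $y_6=y_7=0$, so $u_4$ and $u_5$ are constant. Averaging the equations for $x_2,x_3$ gives $\eta=\e\hat Z_0$. Finally, $\dot Z=iy_1Z+i\e(f-\eta)$. In Fourier coefficients on the torus this reads
\begin{equation}\label{four}
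(y_1-\e^2)\hat Z_0=0,\qquad(\omega\cdot l-y_1)\hat Z_l=\e\hat f_l\quad(l\ne0).
\end{equation}
If $\hat Z_0\ne0$, then $y_1=\nu_j$, and \eqref{four} fails for $l=k_j$.

Suppose that $\hat Z_0=0$. At most one $l$ satisfies $\omega\cdot l=y_1$, and at most one $m$ satisfies $|\nu_m-y_1|<\nu_m/2$. By \eqref{four}, the remaining modes contribute at most $2\e$. So there are distinct nonzero $l,l'$ and numbers $a,b$ with $|a|\ge|b|$ such that
\[
|Z-ae^{il\cdot\theta}-be^{il'\cdot\theta}|\le2\e .
\]
Since $|Z|\ge1$, we get $|a|-|b|\ge1-2\e>2\e$. Hence $|Z-ae^{il\cdot\theta}|<|a|$, and the function $q-l\cdot\theta$ is bounded on $\R^d$. This is impossible, because $q$ is periodic.

The equation for $x_1$ was never used. For $r\ge2$ we put $\omega_1=0$, count $(x_1,y_1)$ as the pair $(q_2,p_2)$, and add $\frac12(p_3^2+\dots+p_r^2)$ to $H_0$. Then $d=6$, $A$ is invertible, and the proof is unchanged. \qed

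\subsection{Proof of $(\mathbf{ii})$}

Put $\nu=(\omega_1+y_3,\omega_2+y_4)$. For $|I|\le1$ this vector lies in the disc $|\nu|\le|\omega|+1$. Fix a small $\e>0$. We choose $R$, $\mu$, $G_1$, $G_2$ and $\delta$, in this order.

By the pigeonhole principle and compactness, there are $R$ and a division of the disc into an even number of narrow closed sectors with the following property. On each sector, $|k\cdot\nu|\le\e$ for a single $k\in\Z^2$ with $0<|k|\le R$. Let
\[
f(x)=\sum_{0<|k|\le R}e^{i(k_1x_1+k_2x_2)},
\]
which is real, and take $\mu>0$ with $\mu\|f\|_\varrho\le\e$.

Sectors of the same parity meet only at the origin. So the functions $\frac12\arcsin(k\cdot\nu/\e)$ define a continuous function on their union. By the Weierstrass theorem there are real polynomials $G_1,G_2$ such that, for every $\nu$ in the disc,
\begin{equation}\label{lock}
|k\cdot\nu-\e\sin2G_j(\nu)|<\mu\quad\text{for some }j\in\{1,2\}\text{ and }0<|k|\le R .
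\end{equation}

Write $\mathbf q=q_1+iq_2$, $\mathbf p=p_1+ip_2$, $\mathbf c=p_7+ip_8$, and put
\[
W=\tfrac12(\sin^2q_1+\sin^2q_2),\qquad\Omega=\e\sin2q_3 .
\]
In $H_0$ we replace the terms $\mathbf p\cdot\mathbf c+p_3p_9$ by
\begin{multline*}
\mathbf p\cdot\big[(1+i\e W)(\mathbf c+i\Omega\nabla W)\big]+p_3p_9\\
+\e(\cos q_1+\cos q_2)+\delta\cos(q_3-G_1(\nu))+\mu f(x)\sin q_1 .
\end{multline*}
We treat the other three products $p_jp_{j+6}$ in the same way, with the indices of $p$ and $q$ increased by $3$ and with $G_2$ in place of $G_1$. For small $\delta>0$ the resulting entire perturbation satisfies $\|H_1\|_\varrho\le C(\varrho)\e$.

Suppose that there is an $\omega'$-torus in $|I|\le1$. The quantities $y_3,y_4,\mathbf c,p_9$ are first integrals, and $(\dot x_1,\dot x_2)=\nu$. Hence $\nu=(\omega_1',\omega_2')$, the functions $u_1,u_2$ are constant, and $f$ has zero mean on the torus. Since $\dot q_3=p_9$, both $q_3$ and $\Omega$ are constant.

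With $U(\mathbf q)=\Omega W-(i\mathbf c)\cdot\mathbf q$ we have
\[
\dot{\mathbf q}=(i-\e W)\nabla U,\qquad \dot U=-\e W|\nabla U|^2 .
\]
The function $\dot U$ has zero mean, so $W\nabla U\equiv0$. The zeros of $W$ are isolated, and therefore $\mathbf q$ is constant.

Now $\dot q_7+i\dot q_8=(1-i\e W)\mathbf p$ shows that $\mathbf p$ has zero mean. Averaging the equation for $\mathbf p$ gives $\sin q_1=\sin q_2=0$. At such a point $W=0$, $\nabla W=0$, and $W''$ is the identity. The equations for $p_3$ and $\mathbf p$ reduce to
\[
\dot p_3=\delta\sin(q_3-G_1(\nu)),\qquad\dot{\mathbf p}=i\Omega\mathbf p\mp\mu f .
\]
The first forces $\Omega=\e\sin2G_1(\nu)$. The second gives $|k\cdot\nu-\Omega|\,|\hat{\mathbf p}_k|=\mu$ for $0<|k|\le R$. Since $|\mathbf p|\le1$, we obtain $|k\cdot\nu-\e\sin2G_1(\nu)|\ge\mu$ for all these $k$. The second group of variables gives the same inequality for $G_2$. This contradicts \eqref{lock}. \qed

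\appendix

\section{Proof of Lemma \ref{linear}}\label{appA}

The Hessian of $h_2$ is invertible, because $S$ and $Q$ are. Take $G\xi=(F\xi,\ \beta\xi-A^{-1}TF\xi)$ with matrices $F,\beta$ to be chosen. For $Y=0$,
\[
h_2=\tfrac12A(P+\beta\xi)\cdot(P+\beta\xi)+\tfrac12KF\xi\cdot F\xi-\tfrac12Q\xi\cdot\xi .
\]
After a linear change of $\xi$ and the dual change of $P$, we have $A=\mathrm{diag}(a_j)$ with $a_j=\pm1$ and $a_1=1$. We take $Q=\mathrm{diag}(Q_j)$. The entries not specified below are $\pm\frac14$, with signs chosen to give the index $m$. Unless stated otherwise $F=0$ and $\beta=0$, and then $\ddot\xi_j=a_jQ_j\xi_j$. The unspecified entries thus give the eigenvalues $\pm\frac12$ or $\pm\frac i2$.

(a) If $m\ge1$, take $Q_1=-1$.

(b) If $m=0$ and $a_j=-1$ for some $j$, take $Q_j=1$ for one such $j$.

(c) If $m=0$, $A$ is positive definite and $r\ge2$, take $Q_1=Q_2=\frac12$ and $\beta\xi=\frac34(-\xi_2,\xi_1,0,\dots,0)$. Then $z=\xi_1+i\xi_2$ satisfies $\ddot z=\frac32i\dot z+\frac12z$, with the solutions $e^{it}$ and $e^{it/2}$.

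(d) If $m=0$, $A>0$ and $r=1$, then $K$ is invertible and not negative definite. Take $Q=1$ and $F\in\R^d$ with $KF\cdot F=2$. Then $\ddot\xi=-\xi$. \qed

\section{Proof of Lemma \ref{exact}}\label{appB}

{\bf Step 1. The reduced function.} Since $\vartheta'\ge\frac12$, $\vartheta$ is a diffeomorphism of the circle. At $\alpha_j=j\pi/2$, $0\le j\le3$, the function $\vartheta(\alpha_j+\xi)-\alpha_j$ is odd and equals $\xi+\frac43(-1)^j\xi^3+O(\xi^5)$. Write $Z=\rho e^{i\vartheta(\alpha)}$. Then
\[
E=\tfrac12P_1^2+\tfrac12(\rho-1)^2+\rho\big(1-\cos(\vartheta(q_1)-\vartheta(\alpha))\big).
\]
This is a Hamiltonian with one degree of freedom and a nondegenerate minimum at $q_1=\alpha$, $P_1=0$. Near the minimum it is a function $\mathcal E(\rho,\alpha,\iota)$ of the action $\iota$, analytic in a full neighborhood of $(1,\alpha_j,0)$. By symmetry $\mathcal E_\alpha=0$ at $\alpha=\alpha_j$. Averaging the quartic term gives
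\[
\mathcal E(\rho,\alpha_j,\iota)=\tfrac12(\rho-1)^2+\sqrt\rho\,\iota+(\beta_j+\tfrac18)\iota^2+O(\iota^3),\qquad\beta_j=2(-1)^j-\tfrac3{16}.
\]
Write $\lambda=q_2$ and
\[
f(\rho,\alpha,\iota,\lambda)=(1+\delta a)\mathcal E-\iota+\delta^2V .
\]
A critical point of $f$ with $\iota>0$ yields a $2\pi$-periodic solution with $\overline{h_Y}=0$. To see this, take $Z'=\frac12e^{i\lambda}$, $P_2=0$, $Y''=0$, and let $(q_1,P_1)$ move on the level of action $\iota$. Its frequency is $1+f_\iota=1$, and $\dot P_2=-f_\lambda=0$. Also $\overline{h_Z}=f_Z=0$, because the mean of $E_Z$ over an orbit is $\mathcal E_Z$. In the same way, a critical point of $f$ with $\iota=0$ yields a critical point of $h$ at which the first oscillator has frequency $1$.

{\bf Step 2. Curves of critical points.} Put
\[
V_0=Z_1\cos^2\lambda+(3+Z_2)\sin^2\lambda,\qquad\Delta=3+Z_2-Z_1 .
\]
Note that $\Delta>0$ on the unit circle. Fix a $12$-dimensional space of polynomials in $Z$ in which the values and gradients at the four points $e^{i\alpha_j}$ can be prescribed uniquely. The same then holds at nearby points, real or complex. Let $m$ bound the degrees. Choose $a$ in this space so that its value and gradient at $e^{i\alpha_j}$ are those of
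\[
2\sqrt{|\beta_j|\Delta}\,\sin\lambda\quad(j\text{ even}),\qquad 2\sqrt{|\beta_j|\Delta}\,\cos\lambda\quad(j\text{ odd}).
\]
To first order at $e^{i\alpha_j}$, the function $V_0-a^2/(4\beta_j)$ then equals $Z_1$ for even $j$ and $3+Z_2$ for odd $j$. In both cases its value there does not depend on $\lambda$, and its derivative in $\alpha$ vanishes.

First take $V=V_0$. For $\alpha=\alpha_j$, $\rho=1+\delta\rho'$ and $\iota=\delta\iota'$ we have
\begin{align*}
\delta^{-2}f&=\tfrac12(\rho'+\tfrac12\iota')^2+\beta_j\iota'^2+a\iota'+V_0+O(\delta),\\
\delta^{-2}f_\alpha&=\iota'\,\partial_\alpha a+\partial_\alpha V_0+O(\delta),
\end{align*}
where the right sides are evaluated at $Z=e^{i\alpha_j}$. By the implicit function theorem, the equations $f_\rho=f_\iota=0$ have a solution
\[
\rho_j(\lambda)=1+O(\delta),\qquad\iota_j(\lambda)=-\delta a/(2\beta_j)+O(\delta^2),
\]
analytic and periodic for $|\mathrm{Im}\,\lambda|<\varrho+1$. Along this curve $f=\mathrm{const}+O(\delta^3)$ and $f_\alpha=O(\delta^3)$.

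Now let $V=V_0+\delta V_1$. We choose the interpolation polynomial $V_1$ so that, at the four points $\rho_j(\lambda)e^{i\alpha_j}$, it cancels these two errors and $\partial_\rho V_1=0$. Its coefficients are bounded. Along each curve $f$ is now constant and $f_\rho=f_\alpha=f_\iota=0$. Hence $f_\lambda=0$ as well.

Each $\iota_j$ has exactly two zeros on the real circle, both simple. This gives eight critical points of $h$, with $q_1=\alpha_j$. Each is the limit of the periodic solutions with $\iota_j(\lambda)>0$.

{\bf Step 3. Floquet multipliers.} For frozen $Y$ the action $\iota$ is conserved and its conjugate angle is cyclic. So the variational equation is block triangular. Its multipliers are $1,1,e^{\pm2\pi i\nu}$, where
\[
\nu^2=(1+\delta^2b)(\tfrac14+f_{\lambda\lambda}).
\]
On the curves $f_{\lambda\lambda}=O(\delta^2)$. Choose $b$ by interpolation so that $\nu=\frac12$ on all four curves. This proves $(\mathbf{iii})$. At $X_0$ the two oscillators are coupled only by terms of order at least three, which gives $(\mathbf{ii})$.

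{\bf Step 4. Proof of $(\mathbf i)$.} Use the coordinates $q$ and
\[
\mathbf n=(P,\ Z-e^{i\vartheta(q_1)},\ Z'-\tfrac12e^{iq_2},\ Y'').
\]
On bounded sets $h=\frac12|\mathbf n|^2+O(\delta|\mathbf n|^2)+\delta^2V$. So $|\nabla h|\le\delta^3$ implies $\mathbf n=\delta^2\mathbf n'$ with bounded $\mathbf n'$. As a function of $(\mathbf n',q)$, the map $\delta^{-2}\nabla_{\mathbf n,q}h$ converges in $C^1$, as $\delta\to0$, to $(\mathbf n'+\nabla_{\mathbf n}V_0,\ \nabla_qV_0)$, with the derivatives of $V_0$ taken at $\mathbf n=0$. There
\[
V_0=\cos\vartheta(q_1)\cos^2q_2+(3+\sin\vartheta(q_1))\sin^2q_2 .
\]
This function has exactly eight critical points, all nondegenerate. By the inverse function theorem, $h$ has exactly eight critical points in the set considered, and the estimates in $(\mathbf i)$ hold. These are the points found in Step 2. \qed

\end{document}
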